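\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title[Marked length spectrum and volume]{On Moebius maps, the marked length spectrum and the volume of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that closed Riemannian manifolds of nonpositive sectional curvature with the same marked length spectrum have the same volume. Nothing is assumed about the dimension, the rank, or the regularity of the horospherical foliations. In rank one the two geodesic flows are conjugate on open sets of full measure, by a homeomorphism preserving the Liouville measure.

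The proof has two ingredients. A boundary map which preserves cross-ratios induces a map on regular geodesics which is differentiable almost everywhere, with symplectic derivative. On a closed manifold of rank one, the remaining geodesics form a set of Liouville measure zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of nonpositive sectional curvature. Freely homotopic closed geodesics of $M$ have equal length, and the resulting function $l_M:\pi_1(M)\to\R$ is the {\it marked length spectrum}. Two such manifolds $M,N$ have the same marked length spectrum if an isomorphism $\pi_1(M)\to\pi_1(N)$ carries $l_M$ to $l_N$. Being aspherical, they then have the same dimension. Burns and Katok \cite{BK} conjectured that in negative curvature they must be isometric. For surfaces this was proved by Otal \cite{Ot1} and Croke \cite{Cr}, and in nonpositive curvature by Croke, Fathi and Feldman \cite{CFF}. In higher dimensions Guillarmou and Lefeuvre \cite{GL} proved it for sufficiently close metrics.

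A first test of the conjecture is whether $M$ and $N$ have the same volume (see \cite[Section 3.3]{CKa}). Croke and Kleiner \cite{CK} showed that manifolds whose geodesic flows are $C^1$ conjugate have equal volumes. However, the conjugacy furnished by the marked length spectrum in negative curvature is a priori only H\"older continuous, and in nonpositive curvature it is not clear that there is a conjugacy at all. Hamenst\"adt \cite{Ha} obtained equality of volumes for negatively curved manifolds when one of them has a $C^1$ Anosov splitting. For smoothness of the conjugacy under pinching assumptions, see Gogolev and Rodriguez Hertz \cite{GRH}. Our main result, proved in section 5, answers the volume question throughout nonpositive curvature:

\begin{theorem}\label{main}
Let $M,N$ be closed Riemannian manifolds of nonpositive sectional curvature with the same marked length spectrum. Then $\vol(M)=\vol(N)$.
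\end{theorem}

In dimension at least three $\pi_1(T^1M)=\pi_1(M)$, so a conjugacy of geodesic flows identifies the marked length spectra. This gives:

\begin{cor}
Closed nonpositively curved manifolds of dimension at least three whose geodesic flows are conjugate by a time-preserving homeomorphism have the same volume.
\end{cor}

A geodesic is {\it regular} if it carries no nonzero parallel normal Jacobi field, and {\it singular} otherwise. We write $T^1M=\Reg\sqcup\Sing$ accordingly, and say that $M$ has {\it rank one} if $\dim M\geq2$ and $\Reg\neq\emptyset$. The known structure theory reduces Theorem \ref{main} to this case, where we prove more:

\begin{theorem}\label{conj}
Let $M,N$ be as in Theorem \ref{main}, and of rank one. There are open flow-invariant sets $W\subset T^1M$, $W'\subset T^1N$ of full measure and a flip-equivariant homeomorphism $\phi:W\to W'$ which conjugates the geodesic flows and preserves the unnormalized Liouville measures. The two flows have the same Lyapunov exponents for these measures.
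\end{theorem}

We work with Moebius maps between boundaries at infinity. Biswas \cite{Bi} studied such maps for CAT(-1) spaces without a group action, together with the conjugacies $\phi_f$ of geodesic flows which they induce. For proper geodesically complete spaces he showed that they extend to $(1,\log 2)$-quasi-isometries. In section 3 we prove a local regularity statement which, in this setting, takes the following form:

\begin{theorem}\label{moeb}
Let $X,Y$ be complete simply connected manifolds with sectional curvatures at most $-1$, and let $f:\partial X\to\partial Y$ be a Moebius homeomorphism. The induced map between the spaces of oriented geodesics is differentiable almost everywhere, with symplectic derivative, and $\phi_f:T^1X\to T^1Y$ preserves the Liouville measures.
\end{theorem}

That the cross-ratio of a small rectangle approximates its symplectic area goes back to Otal \cite{Ot2}, and is central to \cite{Ha}. We apply it to pairs of geodesics through a common point. Their images form a monotone set, and hence a Lipschitz graph. This last step is Minty's device, in the form used by McCann, Pass and Warren \cite{MPW} in optimal transport.

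In nonpositive curvature this argument sees only regular geodesics. To recover the whole volume we need the following, proved in section 4:

\begin{theorem}\label{sing}
For a closed nonpositively curved manifold of rank one, $\Sing$ has Liouville measure zero.
\end{theorem}

The geodesic flow is known to be ergodic on $\Reg$ \cite{Pe,BB}, so this amounts to its ergodicity on $T^1M$. It was recently proved for surfaces by F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW}, and for real analytic metrics by Liu and Liu \cite{LL}; see also \cite{Le}. We use Pesin theory and an inequality of Paternain, Salo and Uhlmann \cite{PSU}. The strategy of inserting cutoffs of an invariant function into an energy inequality for angular Fourier modes is one we recall from recent work on billiards in irrational triangles, and we do not claim it as ours.

Our results stop short of the Burns--Katok conjecture: we do not show that $M$ and $N$ are isometric.

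\section{Regular geodesics and cross-ratios}

Let $X$ be a Hadamard manifold of dimension $n\geq2$. No lower curvature bound is needed in this section or the next.

\subsection{Definitions}

We refer to \cite{Ba,HI} for the following facts. Let $\pi:T^1X\to X$ be the projection and $g_t$ the geodesic flow. The geodesic with initial velocity $v$ is $c_v$, and its endpoints are $v^\pm\in\partial X$. Tangent vectors to $T^1X$ at $v$ orthogonal to the flow are identified with the initial data $(J,J')\in v^\perp\times v^\perp$ of normal Jacobi fields along $c_v$. The manifold $\LL X$ of oriented unparametrized geodesics carries the symplectic form
$$\omega((J_1,J_1'),(J_2,J_2'))=\ip{J_1,J_2'}-\ip{J_1',J_2}.$$
The Liouville measure $\lambda$ on $T^1X$ is, up to a factor depending only on $n$, the product of $|\omega^{n-1}|$ with length along geodesics.

For $\xi\in\partial X$ let $b_\xi$ be a Busemann function, decreasing towards $\xi$, with additive constant chosen continuously in $\xi$. It is convex and $C^2$. Let $U^\pm(v)\geq0$ be the Hessian of $b_{v^\pm}$ at $\pi v$, acting on $v^\perp$. It differs from the Hessian of the distance to $c_v(\pm T)$ by at most $1/T$, so it is continuous in $v$.

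The {\it stable} Jacobi fields are those with $J'=-U^+J$, and their norms are nonincreasing. The {\it unstable} ones are those with $J'=U^-J$. Both families are Lagrangian subspaces. The kernel of $U^+(v)$ consists of the initial values of normal Jacobi fields parallel on $[0,\infty)$, and similarly for $U^-$. Thus, with $S=U^++U^-$, the space
$$P(v):=\ker S(v)$$
is the space of parallel normal Jacobi fields. The vector $v$ is regular if and only if $S(v)>0$, which is an open condition.

Let $\OO_X\subset\partial X\times\partial X$ be the set of pairs $(v^-,v^+)$ with $v$ regular. By the flat strip theorem such a pair determines its geodesic. For $(\eta,\xi)\in\OO_X$ put
$$h_X(\eta,\xi):=\min_X\,(b_\eta+b_\xi).$$
The minimum is attained along the geodesic from $\eta$ to $\xi$. For geodesics $c_1,c_2$ with endpoints $(\eta_1,\xi_1),(\eta_2,\xi_2)$ such that all $(\eta_i,\xi_j)$ lie in $\OO_X$, we define
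$$\chi_X(c_1,c_2):=h_X(\eta_1,\xi_1)+h_X(\eta_2,\xi_2)-h_X(\eta_1,\xi_2)-h_X(\eta_2,\xi_1).$$
This does not depend on the additive constants. If $X$ is CAT(-1), it is twice the logarithm of the cross-ratio $[\xi_1\xi_2\eta_1\eta_2]$ of \cite{Bi}.

\subsection{The cross-ratio near a regular geodesic}

Fix a regular $v$. Let $\Sigma$ be the image under the exponential map of a small disc in $v^\perp$, and use this disc as a coordinate chart on $\Sigma$. To a geodesic near $c_v$ we assign the point $p$ where it meets $\Sigma$ and the restriction $q$ of its unit tangent covector to $T_p\Sigma$. The pair $(p,q)\in v^\perp\times v^\perp$ is a smooth chart on $\LL X$, which we call the chart {\it centred at} $v$. The second fundamental form of $\Sigma$ vanishes at $0$, so the derivative of this chart at $c_v$ is $(J,J')$.

If the geodesic $(p,q)$ has endpoints $(\eta,\xi)$, then
\begin{equation}\label{grad}
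d(b_\eta|_\Sigma)(p)=q,\qquad d(b_\xi|_\Sigma)(p)=-q .
\end{equation}
The coordinate Hessians of $b_\eta|_\Sigma$ and $b_\xi|_\Sigma$ at $z$ tend to $U^-(v)$ and $U^+(v)$ as $(z,\eta,\xi)\to(0,v^-,v^+)$.

\begin{lemma}\label{open}
The set $\OO_X$ is open, the endpoint map is a homeomorphism from the set of regular geodesics onto $\OO_X$, and $h_X$ is continuous. For $(\eta,\xi)$ near $(v^-,v^+)$ we have $h_X(\eta,\xi)=\min_\Sigma(b_\eta+b_\xi)$.
\end{lemma}

\pf Since $S(v)>0$, the function $(b_\eta+b_\xi)|_\Sigma$ is strictly convex, and has a minimum near $0$ depending continuously on $(\eta,\xi)$. At this point $\nabla b_\eta+\nabla b_\xi$ is normal to $\Sigma$. It is also orthogonal to $\nabla b_\eta-\nabla b_\xi$, which is close to $2v$, so it vanishes. The point therefore lies on a geodesic from $\eta$ to $\xi$. This geodesic is close to $c_v$, and so is regular. $\diamond$

\medskip

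We define a quadratic form on $v^\perp\times v^\perp$ by
$$Q_v(J,J'):=\ip{J'-U^-J,\ S^{-1}(J'+U^+J)}.$$
Write $\delta=(J,J')$ as the sum $\delta^s+\delta^u$ of a stable and an unstable vector, and put $\zeta=J'+\frac12(U^+-U^-)J$. Direct substitution gives
\begin{equation}\label{forms}
Q_v(\delta)=-\omega(\delta^s,\delta^u)=\ip{\zeta,S^{-1}\zeta}-\tfrac14\ip{J,SJ}.
\end{equation}

\begin{lemma}\label{expansion}
Let $c_1,c_2$ have coordinates differing by $\delta$ in the chart centred at $v$. As $c_1$ and $c_2$ both tend to $c_v$,
$$\chi_X(c_1,c_2)=Q_v(\delta)+o(|\delta|^2).$$
\end{lemma}

\pf Write $\delta=(p_2-p_1,q_2-q_1)=(J,J')$. Translate the coordinate on $\Sigma$ so that $p_1=0$, and choose the additive constants so that $b_{\eta_i},b_{\xi_i}$ vanish at $p_i$. Then $h_X(\eta_i,\xi_i)=0$. By \eqref{grad} and Taylor's formula, up to errors $o(|z|^2+|J|^2)$,
\begin{align*}
(b_{\eta_2}+b_{\xi_1})(z)&=\ip{J',z}-\ip{q_2,J}+\tfrac12U^+(z,z)+\tfrac12U^-(z-J,z-J),\\
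(b_{\eta_1}+b_{\xi_2})(z)&=-\ip{J',z}+\ip{q_2,J}+\tfrac12U^-(z,z)+\tfrac12U^+(z-J,z-J).
\end{align*}
By uniform convexity both minima occur at points $z=O(|\delta|)$. Put $a=J'-U^-J$ and $b=J'+U^+J$, so that $b-a=SJ$. Up to $o(|\delta|^2)$ the sum of the minima is
$$\tfrac12\ip{J,SJ}-\tfrac12\ip{a,S^{-1}a}-\tfrac12\ip{b,S^{-1}b}=-\ip{a,S^{-1}b},$$
and Lemma \ref{open} gives the result. $\diamond$

\section{Moebius maps and the symplectic structure}

Let $X,Y$ be Hadamard manifolds and $f:\partial X\to\partial Y$ a homeomorphism, so that $\dim X=\dim Y$. Let $\OO\subset\OO_X$ be open, with $(f\times f)(\OO)\subset\OO_Y$. By Lemma \ref{open} we may view $\OO$ as an open subset of $\LL X$, and $f$ induces a homeomorphism $F$ from $\OO$ onto an open subset of $\LL Y$. We say that $f$ is {\it Moebius on} $\OO$ if
$$\chi_Y(Fc_1,Fc_2)=\chi_X(c_1,c_2)$$
whenever all four pairs $(\eta_i,\xi_j)$ lie in $\OO$. We assume this throughout the section.

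\begin{lemma}\label{fibre}
For every $x\in X$, the map $v\mapsto F(c_v)$ is differentiable at almost every point of the open set $\{v\in T^1_xX: c_v\in\OO\}$.
\end{lemma}

\pf Fix $v_0$ in this set, and use charts centred at $v_0$ and at a vector $w_0$ tangent to $F(c_{v_0})$. The geodesics through $x$ near $c_{v_0}$ have coordinates $(0,q)$. Write
$$F(0,q)=(\tilde p(q),\tilde q(q)),\qquad \zeta(q)=\tilde q(q)+\tfrac12(U^+-U^-)(w_0)\,\tilde p(q).$$
The form $Q_{v_0}$ is positive definite on vectors $(0,J')$. Apply Lemma \ref{expansion} in both manifolds and use \eqref{forms} in $Y$. After absorbing the error terms we obtain constants $c,C>0$ such that
$$c|q_1-q_2|^2\leq C|\zeta(q_1)-\zeta(q_2)|^2-c|\tilde p(q_1)-\tilde p(q_2)|^2$$
for all $q_1,q_2$ in a small ball about $0$.

Thus $q\mapsto\zeta(q)$ is injective. By invariance of domain it is a homeomorphism onto an open set, on which $q$ and $\tilde p$ are Lipschitz functions of $\zeta$. Consider the set of $\zeta$ at which one of these functions is not differentiable, or at which $dq/d\zeta$ is singular. By Rademacher's theorem and the area formula, its image under $\zeta\mapsto q$ has measure zero. At every other $q$ the inverse function $\zeta(q)$ is differentiable, and hence so are $\tilde p(q)$ and $\tilde q(q)$. $\diamond$

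\begin{lemma}\label{full}
If $v$ is a point of differentiability in Lemma \ref{fibre}, then $F$ is differentiable at $c_v$, and its derivative is symplectic.
\end{lemma}

\pf Use the chart centred at $v$. The functions
$$k^-(\eta)=d(b_\eta|_\Sigma)(0),\qquad k^+(\xi)=-d(b_\xi|_\Sigma)(0)$$
are topological charts on $\partial X$ near $v^-$ and $v^+$. By \eqref{grad}, the endpoints of the geodesic $(p,q)$ satisfy
$$k^-=q-U^-p+o(|p|+|q|),\qquad k^+=q+U^+p+o(|p|+|q|).$$
Since $S>0$, the local homeomorphism $(p,q)\mapsto(k^-,k^+)$ and its inverse are differentiable at $0$. The same holds in $Y$ at a vector $w$ tangent to $F(c_v)$.

In the coordinates $(k^-,k^+)$ the map $F$ is a product $f^-\times f^+$. The geodesic $(0,q)$ through $\pi v$ has $k^-=k^+=q$, so by hypothesis $q\mapsto(f^-(q),f^+(q))$ is differentiable at $0$. Hence $F$ is differentiable at $c_v$, and its derivative $D$ sends stable vectors to stable vectors and unstable vectors to unstable vectors. Lemma \ref{expansion} gives $Q_w\circ D=Q_v$. By \eqref{forms}, $D$ preserves the pairing by $\omega$ of the stable and unstable subspaces. These are complementary Lagrangians, so $D$ is symplectic. $\diamond$

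\begin{prop}\label{liouville}
The map $F$ is differentiable almost everywhere on $\OO$, with symplectic derivative, and it preserves the measure $|\omega^{n-1}|$.
\end{prop}

\pf The first assertion follows from the two Lemmas and Fubini's theorem. The area formula holds on the set of points of differentiability of a map, since this set is a countable union of sets on which the map is Lipschitz. As $F$ is injective and has Jacobian one there, the measure of $F(E)$ is at least that of $E$ for every Borel set $E\subset\OO$. The same argument applies to $F^{-1}$. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{moeb}:} Here every geodesic is regular and any two distinct boundary points are joined by one, so Proposition \ref{liouville} applies with $\OO=\LL X$. The conjugacy $\phi_f$ covers $F$ and preserves length along geodesics, so it preserves $\lambda$. $\diamond$

\section{The singular set}

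Let $M=X/\Gamma$ be closed, nonpositively curved and of rank one. The set $\Sing$ is closed and flow-invariant, and the geodesic flow has a dense orbit \cite[Chapter III]{Ba}. We write $P^\perp(v)$ for the orthogonal complement of $P(v)$ in $v^\perp$. It is parallel along $c_v$ and invariant under $U^\pm(v)$ and under the Jacobi operator. The constants implicit in $\lesssim$ and $O(\cdot)$, and those denoted by $C$, depend only on $M$.

Supposing that $\lambda(\Sing)>0$, we first find a closed invariant set of positive measure which is tangent to all the non-parallel directions. We then approximate its indicator function by functions which are almost flow-invariant.

\subsection{Tangent directions}

\begin{lemma}\label{exponents}
For almost every $v$, the vectors with negative Lyapunov exponent form the space $\{(J,-U^+J):J\in P^\perp(v)\}$. The corresponding space for the reversed flow is $\{(J,U^-J):J\in P^\perp(v)\}$.
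\end{lemma}

\pf Under parallel transport the spaces $\ker U^+(g_tv)$ increase with $t$. Since $\lambda$ is finite and invariant, their dimension is constant along almost every orbit, and then $\ker U^+=P$ along that orbit. Consider the time-one map on stable fields with values in $P^\perp$, with the norm $|J(0)|$. Its norm is less than one almost everywhere, so by Birkhoff's theorem these fields decay exponentially. Reversing time gives the statement for unstable fields. The complementary fields, those with values in $P$, are affine in $t$ and have exponent zero. $\diamond$

\medskip

We use the following part of Pesin theory for smooth volume-preserving flows \cite{BP}. Through almost every $v$ passes a local strong stable manifold. This is a $C^1$ disc, tangent at $v$ to the space of vectors with negative exponent, all of whose tangent vectors are contracted exponentially. Moreover, if $\Omega$ is a measurable invariant set, then for almost every $v\in\Omega$ almost every point of the disc, for its own volume, belongs to $\Omega$. The same holds for strong unstable manifolds.

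\begin{lemma}\label{tangent}
If $\lambda(\Sing)>0$, there is a closed invariant set $Z\subset\Sing$ with $\lambda(Z)>0$ and the following property. If $z(h)$ is a $C^1$ curve in $T^1M$ with $z(0)=z\in Z$ and $\dot z(0)\in P^\perp(z)\times P^\perp(z)$, then $d(z(h),Z)=o(h)$ as $h\downarrow0$.
\end{lemma}

\pf Choose $\Lambda\subset\Sing$ of positive measure on which $\dim P$ is constant and the local strong stable and unstable discs have radius at least some $r>0$. (If $P^\perp=0$ the discs are points and the last condition is void.) Let $\Omega$ consist of the vectors whose orbits spend infinite time in $\Lambda$ both in the future and in the past. Let $Z$ be the support of $\lambda|_\Omega$.

For almost every $v\in\Omega$ we can choose $t>0$ with $g_tv\in\Lambda$, and pull back the stable disc at $g_tv$ to a disc $D_v$ through $v$, in such a way that almost every point of $D_v$ lies in $\Omega\cap Z$ and satisfies Lemma \ref{exponents}. Then $D_v\subset Z$, and by comparing dimensions,
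\begin{equation}\label{leaf}
T_wD_v=\{(J,-U^+J):J\in P^\perp(w)\}\quad\hbox{for almost every }w\in D_v .
\end{equation}
The backward flow does not decrease $|J|$ on stable fields, and $U^+$ is bounded. Hence the intrinsic distance from $v$ to the boundary of $D_v$ is at least a constant $r'>0$ independent of $v$.

Fix $z\in Z$ and a chart around $z$. Call a vector $\delta$ {\it admissible} if $d(v+h\delta,Z)=o(h)$ as $v\to z$ in $Z$ and $h\downarrow0$. A sum of admissible vectors is admissible.

Let $\delta=(J,-U^+(z)J)$ with $J\in P^\perp(z)$, and let $\theta>0$. As $w\to z$, every limit of vectors in $P(w)$ lies in $P(z)$. By \eqref{leaf} and continuity there is therefore a neighbourhood of $z$, independent of $v$, in which the orthogonal projection of $\delta$ to $T_wD_v$ is within $\theta$ of $\delta$. These projections form a continuous vector field on $D_v$. Following one of its integral curves from $v$ gives $d(v+h\delta,Z)\leq\theta h$, for $v$ near $z$ and $h$ below a bound independent of $v$. The vectors $v$ for which $D_v$ is defined are dense in $Z$, so $\delta$ is admissible.

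The same holds for $(J,U^-(z)J)$. Since $S(z)$ is invertible on $P^\perp(z)$, every vector of $P^\perp(z)\times P^\perp(z)$ is a sum of two vectors of these forms. $\diamond$

\subsection{Almost invariant functions}

For $z\in T^1M$ and $A\in T_{\pi z}M$ put
$$n_z(A):=\bigl(-\ip{R(A,z)z,A}\bigr)^{1/2}.$$
Since the curvature is nonpositive, this is a seminorm in $A$.

\begin{lemma}\label{trilinear}
For all $A,B,E\in T_{\pi z}M$,
$$|\ip{R(z,A)B,E}|\lesssim n_z(A)|B||E|+|A|\,n_z(B)|E|+|A||B|\,n_z(E).$$
\end{lemma}

\pf We may take $A,B,E$ to be unit vectors. The Cauchy--Schwarz inequality for the semidefinite form $\ip{R(\cdot,A)A,\cdot}$ gives $|R(z,A)A|\lesssim |A|\,n_z(A)$. Polarizing,
$$|R(z,A)B+R(z,B)A|\lesssim n_z(A)+n_z(B).$$
Thus $\ip{R(z,A)B,E}$ is alternating in $(A,B,E)$ up to errors of the stated size. Its cyclic sum vanishes by the Bianchi identity, and the Lemma follows. $\diamond$

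\medskip

The square root of a nonnegative $C^2$ function on a closed manifold is Lipschitz (Glaeser's inequality). So $n$ is Lipschitz on the bundle of pairs $(z,A)$ with $|A|=1$. Let $A_t$ denote the parallel transport of $A$ along $c_z$. Choose $L$ such that the flow $(z,A)\mapsto(g_tz,A_t)$ on this bundle is $e^{L|t|}$-Lipschitz, and define
$$N_z(A):=\sup_{t\in\R}e^{-L|t|}\,n_{g_tz}(A_t).$$
Then $N_z$ is a seminorm with kernel $\R z\oplus P(z)$, and $n_z\leq N_z\lesssim|\cdot|$. If $z$ moves at unit speed in $T^1M$ and $A$ is parallel along $\pi z$, then $N_z(A)$ changes at rate $O(|A|)$. If $z$ moves along the geodesic flow, the rate is at most $LN_z(A)$.

Let $G$ be the geodesic vector field, and $\nabla^h$ the horizontal gradient on $T^1M$, including its component along $G$. We write $\|\cdot\|$ for the $L^2$ norm.

\begin{prop}\label{cutoff}
Let $Z$ be as in Lemma \ref{tangent}. There are Lipschitz functions $u_\ep$ on $T^1M$ such that, as $\ep\to0$,
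$$\|u_\ep-1_Z\|\to0,\qquad \|Gu_\ep\|\,\|\nabla^hu_\ep\|\to0 .$$
\end{prop}

\pf Let $\ep$ be small. For $z,v\in T^1M$ with $d(\pi z,\pi v)\leq2\ep$, write $\pi v=\exp_{\pi z}A$. We identify tangent spaces along $s\mapsto\exp(sA)$ by parallel transport, and put $B=v-z$. Define
$$\Phi(z,v):=\frac{|A|^2}{\ep^2}+\frac{|B|^2}{\ep^4}+\frac{N_z(A)^2}{\ep^3},\qquad
\rho(v):=\min\Bigl\{1,\ \inf_{z\in Z}\Phi(z,v)\Bigr\},$$
and $u_\ep:=1-\rho$. The function $\rho$ is Lipschitz, vanishes exactly on $Z$, and equals one outside the $2\ep$-neighbourhood of $Z$. Since $Z$ is closed, $\lambda\{0<\rho<1\}\to0$. The differential of $\rho$ vanishes almost everywhere outside this set. It therefore suffices to prove that
\begin{equation}\label{goal}
|G\rho|\lesssim\ep,\qquad|\nabla^h\rho|\lesssim\ep^{-1}
\end{equation}
at each point $v$ of differentiability with $\rho(v)<1$.

Fix such a $v$ and a minimizer $z\in Z$, and write $N=N_z(A)$. Then
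$$|A|\leq\ep,\qquad|B|\leq\ep^2,\qquad N\leq\ep^{3/2}.$$
Let $z$ and $v$ vary, with base velocities $Y_0,Y_1$ and covariant derivatives $z',v'$, and put $\mu=|Y_0|+|Y_1|$. The Jacobi field $Y(s)$ of the connecting segments satisfies $Y''=O(\ep^2\mu)$. Denoting by $R_s$ the curvature tensor at $\exp(sA)$, the usual formula for the variation of parallel transport gives
\begin{equation}\label{variation}
\begin{split}
A'&=Y_1-Y_0+O(\ep^2\mu),\\
B'&=v'-z'-\int_0^1R_s\bigl(A,(1-s)Y_0+sY_1\bigr)z\,ds+O(\ep^3\mu).
\end{split}
\end{equation}
Derivatives of $N$ and $\Phi$ below are upper right derivatives. Let $A_\perp,B_\perp$ be the components of $A,B$ in $P^\perp(z)$.

\medskip

\noindent{\bf Claim.} We have $n_z(B)\lesssim\ep^3$ and $N\lesssim\ep^2$.

\medskip

\noindent{\bf Proof of Claim:} The function $\Phi$ is Lipschitz. By Lemma \ref{tangent} and minimality, $\Phi'\geq0$ whenever $v$ is fixed and $z$ moves with velocity in $P^\perp(z)\times P^\perp(z)$.

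First take the velocity $(0,B_\perp)$. Then $A'=0$, $B'=-B_\perp$ and $N'\lesssim\ep|B_\perp|$, so
$$0\leq-2\ep^{-4}|B_\perp|^2+C\ep^{-2}N|B_\perp|.$$
Hence $n_z(B)=n_z(B_\perp)\lesssim|B_\perp|\lesssim\ep^2N\leq\ep^3$.

Next take the velocity $(A_\perp,0)$. By \eqref{variation},
$$A'=-A_\perp+O(\ep^3),\qquad B'=-\tfrac12R_0(A,A_\perp)z+O(\ep^3).$$
Thus $(|A|^2)'\leq C\ep^4$. We have $n_z(A_\perp)=n_z(A)\leq N$, so Lemma \ref{trilinear} and the bound on $n_z(B)$ give $(|B|^2)'\leq C(\ep^3N+\ep^5)$. Since $A-A_\perp$ lies in the kernel of $N_z$, we have $N_z(A-hA_\perp)=(1-h)N$, and hence $N'\leq-N+C\ep^2$. Altogether
$$0\leq\Phi'\leq C\ep+C\ep^{-1}N-2\ep^{-3}N^2,$$
which implies $N\lesssim\ep^2$. This proves the Claim.

\medskip

Now keep $z$ fixed and move $v$ horizontally at unit speed. Then $A'=O(1)$, $B'=O(\ep)$ and $N'=O(1)$. By the Claim $\Phi'\lesssim\ep^{-1}$, which gives the second estimate in \eqref{goal}.

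Finally move both $z$ and $v$ along the geodesic flow, so that $z$ stays in $Z$. Here $Y_0=z$, $Y_1=z+B$ and $z'=v'=0$. By \eqref{variation},
$$A'=O(\ep^2),\qquad B'=-\int_0^1R_s(A,z)z\,ds+O(\ep^3).$$
Hence $(|A|^2)'\lesssim\ep^3$ and $N'\leq LN+C|A'|\lesssim\ep^2$. Let $z_s$ be the parallel transport of $z$ to $\exp(sA)$. The Claim and the Lipschitz property of $n$ give
$$n_{z_s}(A)\leq N+C\ep|A|\lesssim\ep^2,\qquad n_{z_s}(B)\leq n_z(B)+C\ep|B|\lesssim\ep^3 .$$
By the Cauchy--Schwarz inequality $|\ip{R_s(A,z)z,B}|\leq n_{z_s}(A)\,n_{z_s}(B)\lesssim\ep^5$, so $(|B|^2)'\lesssim\ep^5$. Each of the three terms of $\Phi$ therefore has derivative at most $C\ep$. The same bounds hold for the reversed flow, and the first estimate in \eqref{goal} follows. $\diamond$

\subsection{An energy inequality}

Expand a function on $T^1M$ in spherical harmonics on the fibres, $u=\sum_{k\geq0}u_k$. Then $G=G_++G_-$, where $G_\pm$ changes the degree by $\pm1$. On a closed nonpositively curved manifold there are constants $D_k\geq1$, with $\prod_kD_k<\infty$, such that
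\begin{equation}\label{beurling}
\|G_-u_k\|\leq D_k\|G_+u_k\|
\end{equation}
for all smooth $u$ and all $k$ \cite[Section 5]{PSU}.

\begin{lemma}\label{energy}
For every Lipschitz function $u$ on $T^1M$ and every $k\geq0$,
$$\|G(u_k)\|^2\lesssim\|Gu\|\,\|\nabla^hu\|.$$
\end{lemma}

\pf By approximation in $H^1$ we may assume that $u$ is smooth. Put $a_k=\|G_+u_k\|$, $b_k=\|G_-u_k\|$ and $e_k=\|(Gu)_k\|$. From $(Gu)_{k+1}=G_+u_k+G_-u_{k+2}$ we get $a_k-b_{k+2}\leq e_{k+1}$. So by \eqref{beurling},
$$a_k^2\leq D_{k+2}^2\,a_{k+2}^2+e_{k+1}(a_k+b_{k+2}).$$
Since $a_l\to0$ as $l\to\infty$, iteration and the Cauchy--Schwarz inequality give
$$a_k^2\lesssim\|Gu\|\,(\|G_+u\|+\|G_-u\|).$$
In an orthonormal basis at a point of $M$ we have $G=\sum_iv_i\nabla^h_i$. Each $\nabla^h_i$ preserves degrees, and the raising and lowering parts of multiplication by $v_i$ have norm at most one. Hence $\|G_\pm u\|\lesssim\|\nabla^hu\|$. Finally $\|G(u_k)\|^2=a_k^2+b_k^2\lesssim a_k^2$ by \eqref{beurling}. $\diamond$

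\medskip

\noindent{\bf Proof of Theorem \ref{sing}:} Suppose that $\lambda(\Sing)>0$, and let $Z$ be given by Lemma \ref{tangent}. By Proposition \ref{cutoff} and Lemma \ref{energy}, each component $(1_Z)_k$ is annihilated by $G$ in the sense of distributions. Viewed as a symmetric $k$-tensor, it lies in the kernel of the symmetrized covariant derivative. This operator has injective symbol, so $(1_Z)_k$ is smooth. A continuous invariant function is constant, because the flow has a dense orbit. Thus $1_Z$ is almost everywhere constant. This is impossible, since $\lambda(Z)>0$ and $Z$ misses the nonempty open set $\Reg$. $\diamond$

\section{Marked length spectrum, geodesic conjugacies and volume}

Write $M=X/\Gamma$ and $N=Y/\Gamma$, where each $\gamma\in\Gamma$ has the same translation length on $X$ and on $Y$. Fix basepoints $o\in X$, $o'\in Y$.

We first suppose that $M$ and $N$ have rank one. Then $\Gamma$ acts minimally on $\partial X$, and the endpoint pairs of axes which bound no flat half-plane are dense in $\partial X\times\partial X$ \cite[Chapter III]{Ba}. Regular vectors are dense, so the open set $\OO_X$ is dense as well. The axes just mentioned are contracting \cite{BF}. All this holds equally for $Y$.

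Wan, Xu and Yang \cite[Theorem 5.1]{WXY} proved that two isometric actions of a group on geodesic spaces, each having two independent contracting elements, have roughly isometric orbits if their translation lengths agree. So there is a constant $K$ with
\begin{equation}\label{rough}
|d_X(\gamma_1o,\gamma_2o)-d_Y(\gamma_1o',\gamma_2o')|\leq K\quad\hbox{for all }\gamma_1,\gamma_2\in\Gamma .
\end{equation}

\begin{lemma}\label{boundary}
There is a $\Gamma$-equivariant homeomorphism $f:\partial X\to\partial Y$, and a continuous choice of additive constants in the Busemann functions, such that
$$(x,y,\xi)\mapsto b_{f\xi}(y)-b_\xi(x)$$
is $\Gamma$-invariant on $X\times Y\times\partial X$.
\end{lemma}

\pf Begin with Busemann functions vanishing at $o$ and $o'$. Call $\xi\in\partial X$ and $\xi'\in\partial Y$ related if $|b_{\xi'}(\gamma o')-b_\xi(\gamma o)|\leq2K$ for all $\gamma$. Passing to limits in \eqref{rough} shows that every point of either boundary is related to some point of the other.

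This point is unique. Indeed, suppose that $b_{\xi'}-b_{\xi''}$ is bounded on an orbit, and hence on $Y$. Along a complete geodesic $c$ ending at $\xi'$, the convex function $b_{\xi''}(c(t))+t$ is then bounded, hence constant, so $\xi''=\xi'$. The same argument applies in $X$. The relation is closed, so it is the graph of a homeomorphism $f$. Boundedness of the difference characterizes $f\xi$, so $f$ is equivariant.

To choose the constants we follow the argument of Gottschalk and Hedlund. Let $\psi^+(\xi)$ and $\psi^-(\xi)$ be the supremum and infimum over $\gamma$ of $b_{f\xi}(\gamma o')-b_\xi(\gamma o)$. The identity $b_{\gamma\xi}(\gamma x)=b_\xi(x)-b_\xi(\gamma^{-1}o)$ and its analogue in $Y$ show that both functions
$$b_{f\xi}(y)-b_\xi(x)-\psi^\pm(\xi)$$
are $\Gamma$-invariant. Thus $\psi^+-\psi^-$ is invariant and lower semicontinuous, so it is constant by minimality. Since $\psi^+$ is lower and $\psi^-$ is upper semicontinuous, both are continuous. We replace $b_{f\xi}$ by $b_{f\xi}-\psi^+(\xi)$. $\diamond$

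\medskip

\noindent{\bf Proof of Theorem \ref{conj}:} Identify the two boundaries by $f$, and let $\OO=\OO_X\cap\OO_Y$. This set is open, dense and $\Gamma$-invariant. Let $\widetilde W\subset T^1X$ and $\widetilde W'\subset T^1Y$ be the sets of vectors with endpoints in $\OO$, and let $W,W'$ be their quotients by $\Gamma$. They are nonempty open flow-invariant sets of regular vectors. By ergodicity on $\Reg$ and Theorem \ref{sing}, they have full measure in $T^1M$ and $T^1N$.

By Lemmas \ref{open} and \ref{boundary}, the function $h_Y-h_X$ on $\OO$ is continuous and $\Gamma$-invariant. It defines a continuous flow-invariant function on $W$, and so is constant. Hence $f$ is Moebius on $\OO$. After adding one constant to all the Busemann functions of $Y$, we may assume that $h_X=h_Y$ on $\OO$.

For $v\in\widetilde W$ let $\phi(v)$ be the unique vector of $\widetilde W'$ with the same endpoints as $v$ and with
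$$b_{v^+}(\pi\phi(v))=b_{v^+}(\pi v).$$
This is a $\Gamma$-equivariant homeomorphism which commutes with the flows. Since $h_X=h_Y$, the same equation holds for $b_{v^-}$, so $\phi$ is flip-equivariant. It covers the map $F$ of section 3 and preserves length along geodesics. By Proposition \ref{liouville} it preserves the Liouville measures, and so does the induced map $W\to W'$. The derivative of $F$ is a measurable conjugacy between the linearized flows on normal Jacobi fields, so the Lyapunov exponents agree. $\diamond$

\medskip

We can now prove the main theorem.

\medskip

\noindent{\bf Proof of Theorem \ref{main}:} We use induction on the dimension. We may replace $\Gamma$ by a subgroup of finite index, since this multiplies both volumes by the index.

\medskip

\noindent Case 1. One of $X,Y$ has a Euclidean de Rham factor. By Eberlein's theorems \cite{Eb1,Eb2}, the dimension $k$ of this factor is the rank of the unique maximal normal abelian subgroup $Z$ of $\Gamma$. So $X=\R^k\times X'$ and $Y=\R^k\times Y'$. After passing to finite index, $Z$ is central, it acts as a lattice of translations on $\R^k$ and trivially on $X',Y'$, and $\Gamma/Z$ acts freely, properly and cocompactly on $X'$ and $Y'$.

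The action of $\Gamma$ on the Euclidean factor of $X$ is then by translations $\tau(\gamma)$. Writing $l_{X'}$ for translation length on $X'$, we have
$$l_M(z\gamma)^2=|\tau(z)+\tau(\gamma)|^2+l_{X'}(\gamma)^2\qquad(z\in Z,\ \gamma\in\Gamma).$$
Thus $l_M$ determines the Gram matrix of $\tau(Z)$, then the products $\ip{\tau(z),\tau(\gamma)}$, and hence $|\tau(\gamma)|$ and $l_{X'}(\gamma)$. The volume of $M$ is the covolume of $\tau(Z)$ times the volume of $X'/(\Gamma/Z)$. The same holds for $N$, and we conclude by induction.

\medskip

\noindent Case 2. There is no Euclidean factor, and a subgroup of finite index is a nontrivial product $\Gamma_1\times\Gamma_2$. This subgroup has trivial centre. By the splitting theorem of Gromoll--Wolf and Lawson--Yau (see \cite{BGS,Eb2}), the corresponding covers are Riemannian products $M_1\times M_2$ and $N_1\times N_2$ with $\pi_1(M_i)=\pi_1(N_i)=\Gamma_i$. The manifolds $M_i,N_i$ have the same marked length spectrum, and again we conclude by induction.

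\medskip

\noindent Case 3. In the remaining case, the rank rigidity theorem and Eberlein's splitting theorem for lattices show that each of $M,N$ either has rank one, or is an irreducible locally symmetric space of rank at least two \cite{Ba,Eb2}. If both have rank one, Theorem \ref{conj} gives $\lambda(T^1M)=\lambda(T^1N)$, and so $\vol(M)=\vol(N)$.

Otherwise, say, $M$ is locally symmetric of rank at least two. Let $X_1,\dots,X_r$ be the de Rham factors of $X$. By the Gromov--Eberlein rigidity theorem \cite{BGS,Eb2}, $Y$ is equivariantly isometric to the product of the $X_i$ with distances multiplied by constants $c_i>0$. Equality of lengths gives $\sum_ic_i^2|v_i|^2=\sum_i|v_i|^2$ for every unit vector $(v_1,\dots,v_r)$ tangent to an axis of $\Gamma$ in $X$. Such vectors are dense \cite{BBS}. Hence every $c_i$ equals one, and $M,N$ are isometric. $\diamond$

\begin{thebibliography}{WXY}

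\bibitem[Ba]{Ba} W. Ballmann, {\it Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.

\bibitem[BB]{BB} W. Ballmann and M. Brin, On the ergodicity of geodesic flows, {\it Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem[BBS]{BBS} W. Ballmann, M. Brin and R. Spatzier, Structure of manifolds of nonpositive curvature II, {\it Ann. of Math.} 122 (1985).

\bibitem[BGS]{BGS} W. Ballmann, M. Gromov and V. Schroeder, {\it Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem[BP]{BP} L. Barreira and Ya. Pesin, {\it Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BF]{BF} M. Bestvina and K. Fujiwara, A characterization of higher rank symmetric spaces via bounded cohomology, {\it Geom. Funct. Anal.} 19 (2009).

\bibitem[Bi]{Bi} K. Biswas, On Moebius and conformal maps between boundaries of CAT(-1) spaces, arXiv:1203.6212.

\bibitem[BK]{BK} K. Burns and A. Katok, Manifolds with non-positive curvature, {\it Ergodic Theory Dynam. Systems} 5 (1985).

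\bibitem[Cr]{Cr} C. Croke, Rigidity for surfaces of non-positive curvature, {\it Comment. Math. Helv.} 65 (1990).

\bibitem[CFF]{CFF} C. Croke, A. Fathi and J. Feldman, The marked length-spectrum of a surface of nonpositive curvature, {\it Topology} 31 (1992).

\bibitem[CKa]{CKa} C. Croke and M. Katz, Universal volume bounds in Riemannian manifolds, arXiv:math/0302248.

\bibitem[CK]{CK} C. Croke and B. Kleiner, Conjugacy and rigidity for manifolds with a parallel vector field, {\it J. Differential Geom.} 39 (1994).

\bibitem[Eb1]{Eb1} P. Eberlein, Euclidean de Rham factor of a lattice of nonpositive curvature, {\it J. Differential Geom.} 18 (1983).

\bibitem[Eb2]{Eb2} P. Eberlein, {\it Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem[GRH]{GRH} A. Gogolev and F. Rodriguez Hertz, Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows, arXiv:2609.10769.

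\bibitem[GL]{GL} C. Guillarmou and T. Lefeuvre, The marked length spectrum of Anosov manifolds, {\it Ann. of Math.} 190 (2019).

\bibitem[Ha]{Ha} U. Hamenst\"adt, Cocycles, symplectic structures and intersection, {\it Geom. Funct. Anal.} 9 (1999).

\bibitem[HI]{HI} E. Heintze and H.-C. Im Hof, Geometry of horospheres, {\it J. Differential Geom.} 12 (1977).

\bibitem[Le]{Le} T. Lefeuvre, On the singular set of the geodesic flow on nonpositively curved surfaces, arXiv:2610.16612.

\bibitem[LL]{LL} F. Liu and X. Liu, The ergodicity of geodesic flows on rank one manifolds of nonpositive curvature, arXiv:2609.12381.

\bibitem[MPW]{MPW} R. McCann, B. Pass and M. Warren, Rectifiability of optimal transportation plans, {\it Canad. J. Math.} 64 (2012).

\bibitem[Ot1]{Ot1} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, {\it Ann. of Math.} 131 (1990).

\bibitem[Ot2]{Ot2} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, {\it Rev. Mat. Iberoamericana} 8 (1992).

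\bibitem[PSU]{PSU} G. Paternain, M. Salo and G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, {\it Math. Ann.} 363 (2015).

\bibitem[Pe]{Pe} Ya. Pesin, Geodesic flows on closed Riemannian manifolds without focal points, {\it Math. USSR-Izv.} 11 (1977).

\bibitem[RRW]{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz and W. Wu, Ergodicity of the geodesic flow on nonpositively curved surfaces, arXiv:2610.27697.

\bibitem[WXY]{WXY} R. Wan, X. Xu and W. Yang, Marked length spectrum rigidity in groups with contracting elements, arXiv:2402.10165.

\end{thebibliography}

\end{document}
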